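\documentclass{amsart}
\usepackage{amssymb,enumitem,microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\gi}{\mathfrak{i}}
\newcommand{\Qlbar}{\overline{\Q}_l}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\iso}{\xrightarrow{\sim}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
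\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Fss}{\mathrm{F\mbox{-}ss}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\WD}{WD}

\title[Monodromy without potential automorphy]
{Monodromy over CM fields without potential automorphy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Allen and Newton proved that the $l$-adic Galois representations attached to a
weight $0$ cuspidal automorphic representation of $\GL_2$ over a CM field have
the expected monodromy away from $l$, for $l$ in a set of density one. We give
a simpler proof, in which one patching argument and one identity in the
Iwahori--Hecke algebra replace potential automorphy and automorphy lifting.
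The proof works in every regular algebraic weight.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\footnotesize\tableofcontents}

\section{Introduction}

To a regular algebraic cuspidal automorphic representation $\pi$ of $\GL_n$
over a CM field $F$ and an isomorphism $\iota:\Qlbar\iso\C$,
Harris--Lan--Taylor--Thorne \cite{HLTT} and Scholze \cite{Sch15} attach a
Galois representation $r_\iota(\pi)$. At each finite place $v\nmid l$ it should
match $\pi_v$ under the local Langlands correspondence. This is known for
polarizable $\pi$, where the geometry of Shimura varieties gives access to the
monodromy operator \cite{TY,Car}.

In general $r_\iota(\pi)$ is constructed only by $l$-adic approximation. Varma
\cite{Var} showed that the approximation determines the semisimplification at
$v$. It gives no lower bound on the monodromy, since nonzero nilpotent matrices
can tend to zero. The recent compatibility theorems for torsion classes
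\cite{Hev} and for places above $l$ \cite{AHTW} have the same limitation. In
rank two one can say more.

\begin{theorem}\label{thm:main}
Let $F$ be a CM field. For each regular algebraic cuspidal automorphic
representation $\pi$ of $\GL_2(\A_F)$, the following holds for all primes $l$
in a set of Dirichlet density one: for every $\iota:\Qlbar\iso\C$ and every
finite place $v\nmid l$ of $F$,
\begin{equation}\label{eq:lgc}
\iota\WD(r_\iota(\pi)|_{G_{F_v}})^{\Fss}\cong
\rec_{F_v}(\pi_v\lvert\det\rvert^{-1/2}).
\end{equation}
\end{theorem}

In weight $0$ this is due to Allen and Newton \cite[Theorem~1.1]{AN}, and our
purpose is to give a simpler proof. The weight enters only through an
inequality that holds for large $l$, so we do not restrict it. In general
weight, Yang \cite{Yang} has treated ordinary primes under hypotheses on the
residual representation, and Matsumoto \cite{Mat} has obtained a set of primes
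of positive density. We deduce Theorem~\ref{thm:main} from a statement about a
single prime, Theorem~\ref{thm:one-prime}, whose weight $0$ case is
\cite[Theorem~4.1]{AN}.

\subsection*{Method of proof}
By Varma's theorem and base change, there is one situation to exclude: $\pi_v$
is an unramified twist of the Steinberg representation, but
$\rho=r_\iota(\pi)$ is unramified at $v$. Following a strategy of Luu
\cite{Luu}, Allen and Newton find a second automorphic lift of $\rhobar$ that
is unramified at $v$, and then apply the automorphy lifting theorem of
\cite{ACC}. They can construct this lift only over an extension of $F$. The
construction uses Moret-Bailly's theorem, twisted Hilbert modular varieties,
local points on them (found by Fontaine--Laffaille, Dieudonn\'e and Serre--Tate
theory), potential modularity of elliptic curves, and a further application of
the lifting theorem at an auxiliary prime. The proofs in \cite{Yang,Mat} also
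pass through potential automorphy.

We need no second automorphic representation. We patch cohomology at Iwahori
level, where $\pi$ itself contributes. The patched module is supported on a
space built from local deformation spaces, and $\pi$ defines a point $x$ of
this space. There are three steps.
\begin{enumerate}
\item By Taylor's Ihara avoidance, the support is the whole space.
\item Since $\pi_v$ has no spherical vector, Nakayama's lemma shows that the
patched module has none near $x$. An identity in the Iwahori--Hecke algebra
(Lemma~\ref{lem:hecke}) then forces the Frobenius eigenvalues at $v$ to have
ratio $q_v$ everywhere near $x$.
\item If $\rho$ is unramified at $v$, the Frobenius matrix can be moved freely
starting from $x$, so this ratio is not constant. This is a contradiction.
\end{enumerate}

None of the geometry listed above is used, and neither is the lifting theorem.
We do use the inputs to the proof of the lifting theorem, which are collected
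in Theorem~\ref{thm:input}. At $v$ they constrain only characteristic
polynomials, so they do not detect monodromy. The patching argument is written
out in full. Thus the substantial results we quote form a proper subset of
those on which \cite{AN} depends.

\subsection*{Notation}
CM fields are imaginary, $F^+$ is the maximal totally real subfield of $F$, and
$c$ is complex conjugation. For a finite place $w$, we write $q_w$ for the size
of the residue field and $\Frob_w$ for a geometric Frobenius element. The usual
spherical Hecke operators are $T_{w,1}$ and $T_{w,2}$, and
$P_w(X)=X^2-T_{w,1}X+q_wT_{w,2}$.

From now on $\pi$ is a regular algebraic cuspidal automorphic representation of
$\GL_2(\A_F)$. Its weight $(\xi_{\tau,1}\ge\xi_{\tau,2})_{\tau:F\to\C}$ is
normalized as in \cite{ACC}, so that weight $0$ means $\xi=0$. Given $\iota$,
we put $\rho=r_\iota(\pi)$ and let $\rhobar$ be its semisimplified reduction. A
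\emph{special} representation is a twist of the Steinberg representation. By
\emph{Varma's theorem} we mean the statement that the two sides of
\eqref{eq:lgc} have isomorphic underlying Weil group representations, for all
$l$, $\iota$ and $v\nmid l$ \cite{Var}.

\subsection*{Acknowledgements}
Patching complexes is due to Calegari and Geraghty \cite{CG}, and the use of
ultrafilters in patching to Scholze \cite{Sch18}.
Proposition~\ref{prop:support} is Taylor's Ihara avoidance \cite{Tay}, in the
derived form found in \cite[\S6.3]{ACC}; we phrase it with cycles, as Shotton
does in \cite[\S4.3]{Sho}. Lowering the level after a solvable base change goes
back to Skinner and Wiles \cite{SW}. When cohomology lies in a single degree,
comparing patched modules at Iwahori and spherical level is a familiar idea;
see \cite{Sho,MS}. Section~\ref{sec:reductions} consists of standard
reductions, modelled on \cite[\S\S6.5, 7.1]{ACC} and \cite[\S2]{AN}. The
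contribution of this note is the argument of Proposition~\ref{prop:lowering}.

\section{Compatible systems and base change}\label{sec:reductions}

We need two notions from \cite{ACC}. A finite subgroup
$\Gamma\subset\GL_2(\overline{\F}_l)$ is \emph{enormous} if it acts
irreducibly, has no quotient of order $l$, satisfies
$H^0(\Gamma,\ad^0)=H^1(\Gamma,\ad^0)=0$, and every simple submodule of $\ad^0$
contains a nonzero vector fixed by some element of $\Gamma$ with distinct
eigenvalues. We call $\rhobar$ \emph{decomposed generic} if there is a prime
$p\ne l$, totally split in $F$, such that at each $w\mid p$ the representation
$\rhobar$ is unramified and its Frobenius eigenvalues have ratio outside
$\{1,p,p^{-1}\}$. This is the version used in \cite{AN}, and it implies the
condition of \cite[Definition~4.3.1]{ACC}.

\begin{defn}
An isomorphism $\iota:\Qlbar\iso\C$ is \emph{good} for $\pi$ if:
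\begin{enumerate}[label=(G\arabic*)]
\item $l\ge5$, both $F$ and $\pi$ are unramified above $l$, and for every
$\tau$ we have
$\xi_{\tau,1}-\xi_{\tau,2}+\xi_{\tau c,1}-\xi_{\tau c,2}<l-4$;
\item $\rhobar$ is decomposed generic, $\rhobar(G_{F(\zeta_l)})$ is enormous,
and $\rhobar(\sigma)$ is scalar for some
$\sigma\in G_F\setminus G_{F(\zeta_l)}$.
\end{enumerate}
\end{defn}

As $l$ and $\iota$ vary, the $r_\iota(\pi)$ form an extremely weakly compatible
system in the sense of \cite[\S7.1]{ACC}. The next statement is
\cite[Lemmas~7.1.1--7.1.3]{ACC} for this system. The density assertion rests on
a theorem of Larsen \cite{Lar}.

\begin{prop}\label{prop:larsen}
One of the following holds.
\begin{enumerate}
\item The system is the sum of the systems of two algebraic Hecke characters.
\item It is induced from the system of an algebraic Hecke character of a
quadratic extension of $F$.
\item Every $r_\iota(\pi)$ has finite projective image.
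\item Every $r_\iota(\pi)$ is irreducible on all open subgroups of $G_F$.
Moreover, for $l$ in a set of Dirichlet density one and every $\iota$, the
group $\rhobar(G_F)$ contains a conjugate of $\SL_2(\F_l)$.
\end{enumerate}
\end{prop}

\begin{lemma}\label{lem:good}
If $\pi$ is special at some place $v$, then for $l$ in a set of Dirichlet
density one, every $\iota:\Qlbar\iso\C$ is good for $\pi$.
\end{lemma}

\begin{proof}
We go through the cases of Proposition~\ref{prop:larsen}. By strong
multiplicity one for isobaric representations, case (1) contradicts
cuspidality. In case (2) it shows that $\pi$ is an automorphic induction, and
these have no special components. Case (3) is impossible because, by Varma's
theorem, $\rho(\Frob_v)$ has eigenvalues with ratio $q_v$ when $v\nmid l$. So
we are in case (4), and it suffices to treat all large $l$ in the set given
there. Condition (G1) is then clear.

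Let $l>5$. The group $\SL_2(\F_l)$ is perfect, so $\rhobar(G_{F(\zeta_l)})$
contains a conjugate of it. Thus $\rhobar(G_{F(\zeta_l)})$ is irreducible,
which for $l>5$ implies that it is enormous \cite[Lemma~3.2.3]{GN}. By
Dickson's classification, the projective image of $\rhobar$ is $\mathrm{PSL}_2$
or $\mathrm{PGL}_2$ of a finite field, and its abelianization has order at most
$2$. Since $[F(\zeta_l):F]=l-1>2$, the kernel of the projective representation
is not contained in $G_{F(\zeta_l)}$. This gives $\sigma$.

It remains to find $p$. Let $\alpha_w,\beta_w\in\overline{\Q}$ be the roots of
the Hecke polynomial of $\pi$ at an unramified place $w$. For one fixed member
of the system, the image of every open subgroup of $G_F$ has Zariski closure
containing $\SL_2$. So the analytic function $\tr^2-4\det$ vanishes on no
nonempty open subset of the image, and its zero set has Haar measure zero. By
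Chebotarev's theorem, the places with $\alpha_w=\beta_w$ have density zero. We
can therefore fix a prime $p$, totally split in $F$, such that $\pi_w$ is
unramified and $\alpha_w\ne\beta_w$ for all $w\mid p$. As $\pi_w$ is generic,
we also have $\alpha_w/\beta_w\ne p^{\pm1}$. These finitely many inequalities
between algebraic numbers persist modulo every prime above $l$ once $l$ is
large.
\end{proof}

The results of \cite{ACC} require some auxiliary conditions, which base change
provides.

\begin{lemma}\label{lem:bc}
Let $\iota$ be good for $\pi$. After replacing $F$ by a solvable Galois CM
extension and $\pi$ by its base change, we may assume that $\iota$ is still
good and that there is a finite set of finite places
$S=\{w\mid l\}\sqcup\Sigma\sqcup\{w_1,w_2\}$ with the following properties.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item $\Sigma=\Sigma^c$, and $\pi$ is unramified outside $\Sigma$. For
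$w\in\Sigma$, the representation $\pi_w$ has a nonzero Iwahori-fixed vector,
$q_w\equiv1\bmod l$, and $\rhobar|_{G_{F_w}}$ is trivial.
\item Each prime that ramifies in $F$ or lies below $S$ splits in an imaginary
quadratic subfield of $F$.
\item Each $l$-adic place of $F^+$ has local degree at most $[F^+:\Q]/5$.
\item The residue characteristics of $w_1,w_2$ are distinct, odd and unramified
in $F$, and $H^2(F_{w_i},\ad\rhobar)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ be the Galois closure over $\Q$ of
$\overline{F}{}^{\ker\rhobar}(\zeta_l)$. Choose a nonempty finite set $P$ of
primes, with $l\notin P$, such that $\pi$ is unramified away from $P$. For
$p\in P$, choose a finite Galois extension $L_p/\Q_p$ of degree at least $5$
that contains $\zeta_l$ and every $F_w$ with $w\mid p$. Take it so large that,
over $L_p$, each $\rhobar|_{G_{F_w}}$ is trivial and the Weil group
representation underlying each $\rec_{F_w}(\pi_w)$ is unramified. By
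\cite[Lemma~4.1.2]{CHT}, there is a totally real solvable Galois extension
$L_0/\Q$, linearly disjoint from $M$, which is totally split at $l$ and has
completion $L_p$ at each $p\in P$.

Let $m$ be the product of $8$, $l$, the primes in $P$, and the primes ramified
in $ML_0$. Choose in turn primes $p_1,p_2,p_3\equiv-1\bmod m$ with
\[
p_2\equiv-1\bmod p_1,\qquad p_3\equiv-1\bmod p_2,\qquad p_3\equiv1\bmod p_1.
\]
The field $L_i=\Q(\sqrt{-p_i})$ is ramified only at $p_i$, and every prime
dividing $m$ splits in it. Moreover $p_1$ splits in $L_2$, $p_2$ splits in
$L_3$, and $p_3$ splits in $L_1\subset\Q(\zeta_{p_1})$. Put $L=L_0L_1L_2L_3$
and $F'=FL$.

Ramification at the $p_i$ shows that
$\Gal(ML/\Q)=\Gal(M/\Q)\times\Gal(L/\Q)$. Hence $G_{F'}$ surjects onto
$\Gal(M/F)$, and the last two conditions of (G2) persist. So does the first:
replace the prime $p$ in its definition by one that splits completely in $L$
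and has the same Frobenius class in $\Gal(M/\Q)$. As $\rho|_{G_{F'}}$ is
irreducible, the base change of $\pi$ to $F'$ is cuspidal and regular
algebraic, and its weight, local parameters and Galois representation are
obtained by restriction \cite[Proposition~6.5.13]{ACC}. So (G1) persists too.

Let $\Sigma$ consist of the places of $F'$ above $P$. By (G2) and Chebotarev's
theorem, choose places $w_1,w_2$ of $F'$ of degree one, above distinct primes
not dividing $mp_1p_2p_3$, with $\rhobar(\Frob_{w_i})$ scalar and
$q_{w_i}\not\equiv1\bmod l$. Local duality gives (P4). The primes below the
$w_i$ split in $L_1$, because the $w_i$ have degree one. Now (P1) and (P2) hold
by construction, and (P3) holds because $l$ splits completely in $L_0$.
\end{proof}

\section{Patching}\label{sec:patching}

In this section $\iota$ is good for $\pi$, and (P1)--(P4) hold. Fix
$v\in\Sigma$, and put $q=q_v$ and $d=[F^+:\Q]$. Let $E\subset\Qlbar$ be a
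sufficiently large finite extension of $\Q_l(\zeta_l)$, with ring of integers
$\cO$ and uniformizer $\varpi$. Actions on complexes, and isomorphisms between
them, are understood in the derived category. Perfect complexes are represented
by bounded complexes of finite free modules.

\subsection*{The Iwahori--Hecke algebra}
Let $I\subset\GL_2(F_v)$ be the standard Iwahori subgroup, with volume $1$, and
let $\cH=\cO[I\backslash\GL_2(F_v)/I]$. Let $u,\omega\in\cH$ be the
characteristic functions of $\GL_2(\cO_{F_v})$ and of
$I\left(\begin{smallmatrix}0&1\\ \varpi_v&0\end{smallmatrix}\right)$, where
$\varpi_v$ is a uniformizer of $F_v$. Then $u$ and $\omega^{\pm1}$ generate
$\cH$, the element $\omega^2$ is central, and $u^2=(q+1)u$. The idempotent
$u/(q+1)\in\cH$ is the projection onto spherical vectors. Put
\[
t=u\omega+\omega u-(q+1)\omega,\qquad s=q\omega^2,\qquad
\delta=qt^2-(q+1)^2s.
\]

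\begin{lemma}\label{lem:hecke}
The elements $t$ and $s$ are central, and they act on spherical vectors as
$T_{v,1}$ and $qT_{v,2}$. Any $\cH$-module killed by $u$ is killed by $\delta$.
\end{lemma}

\begin{proof}
The relations above give $\omega t=t\omega$ and $ut=u\omega u=tu$. On a
spherical vector $t$ acts as $u\omega$, which is the sum over the $q+1$ cosets
defining $T_{v,1}$. The assertions about $s$ are clear. If $u$ acts as zero,
then $t$ acts as $-(q+1)\omega$, so $qt^2$ acts as $(q+1)^2s$.
\end{proof}

By Bernstein's description of the centre of $\cH$, a central element is
determined by its action on spherical vectors. So $t$ and $s$ are the central
elements that act on each irreducible representation $\Pi_v$ with $\Pi_v^I\ne0$
by the trace and determinant of $\Frob_v$ on
$\rec_{F_v}(\Pi_v\lvert\det\rvert^{-1/2})$. In the notation of
\cite[\S3.1]{ACC}, this says that $X^2-tX+s=P_{v,\Frob_v}(X)$.

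\subsection*{Taylor--Wiles systems}
For each $w\in\Sigma$, choose distinct characters
$\chi_{w,1},\chi_{w,2}:\cO_{F_w}^\times\to\mu_l(\cO)$, and view them as
characters of inertia by class field theory. A superscript $\bullet$ stands for
either $1$ or $\chi$. For $w\in S$, let $R_w^\bullet$ be the quotient of the
universal lifting ring of $\rhobar|_{G_{F_w}}$ that classifies:
\begin{itemize}
\item if $w\mid l$, Fontaine--Laffaille lifts with the weights prescribed by
$\xi$;
\item if $w\in\{w_1,w_2\}$, all lifts;
\item if $w\in\Sigma$, lifts in which each inertia element $\sigma$ has
characteristic polynomial $(X-1)^2$ when $\bullet=1$, and
$(X-\chi_{w,1}(\sigma))(X-\chi_{w,2}(\sigma))$ when $\bullet=\chi$.
\end{itemize}
Let $\rho_v^\square$ be the universal lift over $R_v^1$. Let $\gi\subset R_v^1$
be the ideal generated by the entries of $\rho_v^\square(\sigma)-1$ for
$\sigma$ in inertia, and put
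\[
D=q\bigl(\tr\rho_v^\square(\Frob_v)\bigr)^2
-(q+1)^2\det\rho_v^\square(\Frob_v)\in R_v^1.
\]

Let $K=\prod_wK_w$, where $K_w$ is the Iwahori subgroup for $w\in\Sigma$, the
pro-$w$ Iwahori subgroup for $w\in\{w_1,w_2\}$, and $\GL_2(\cO_{F_w})$
otherwise. Let $X_K$ be the locally symmetric space of level $K$, of dimension
$4d-1$, and let $\cV$ be the $\cO$-local system of weight $\xi$, both as in
\cite[\S2]{ACC}. Let $\gm$ be the maximal ideal of the spherical Hecke algebra
away from $S$ that corresponds to $\rhobar$, and put
\[
H=H^*(X_K,\cV)_\gm[1/l].
\]

\begin{theorem}[\cite{ACC}]\label{thm:input}
There are integers $g,h,\nu$ for which, with
\[
\Lambda=\cO[[y_1,\dots,y_h]],\qquad
R^\bullet=\Bigl(\widehat{\bigotimes}_{w\in S}R_w^\bullet\Bigr)
[[X_1,\dots,X_g]],
\]
$\ga=(y_1,\dots,y_h)$ and $n=\dim\Lambda-(2d-1)$, the following hold.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item Every irreducible component of $\Spec R^\bullet$ has dimension $n$ and
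generic point of characteristic $0$, and $\Spec R^\chi$ is irreducible. We have
$R^1/\varpi\cong R^\chi/\varpi$. Each irreducible component of
$\Spec R^1/\varpi$ lies on exactly one irreducible component of $\Spec R^1$.

\item $H$ is concentrated in degrees $[d,3d-1]$. As a module for $\cH$ and the
$T_{w,i}$ with $w\notin S$, the space $H\otimes_{E,\iota}\C$ is a direct sum of
spaces $(\Pi^\infty)^K$ with $\Pi$ cuspidal, and $\pi$ contributes.

\item For each $N\ge1$ there are:
\begin{itemize}
\item a finite set $Q_N$ of places $w\notin S$ with $q_w\equiv1\bmod l^N$;
\item a quotient $\Lambda_N$ of $\Lambda$ by an ideal contained in
$\ga\cap\gm_\Lambda^N$;
\item a commutative $\Lambda_N$-algebra $\bT_N$, with elements $T_{w,i}$ for
$w\notin S\cup Q_N$;
\item perfect complexes $C_N^\bullet$ over $\Lambda_N$ with actions of $\bT_N$,
and a commuting action of $\cH$ on $C_N^1$.
\end{itemize}
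There is a $\bT_N$-equivariant isomorphism $C_N^1/\varpi\cong C_N^\chi/\varpi$.
There is an isomorphism $C_N^1/\ga\cong R\Gamma(X_K,\cV)_\gm$, equivariant for
$\cH$ and these $T_{w,i}$.

\item The image $T_N^\bullet$ of $\bT_N$ in $\End(C_N^\bullet)$ is local. It
has an ideal $J_N^\bullet$ with $(J_N^\bullet)^\nu=0$, and there is a
surjection of $\cO$-algebras
$f_N^\bullet:R^\bullet\to T_N^\bullet/J_N^\bullet$. There is a continuous
representation $\rho_N:G_F\to\GL_2(T_N^1/J_N^1)$, unramified with Frobenius
polynomial $P_w(X)$ at each $w\notin S\cup Q_N$, whose restriction to $G_{F_v}$
is conjugate to $f_N^1\circ\rho_v^\square$.

\item If $z\in T_N^1$ lifts $f_N^1(D)$, then $(\delta-z)^\nu=0$ in
$\End(C_N^1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We locate these statements in \cite{ACC}. Our hypotheses imply the standing
assumptions of \cite[\S6.5.1]{ACC} in rank $2$, with $l$ and $\Sigma$ in the
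roles of $p$ and $R$. In particular, (P3) implies that after any two $l$-adic
places of $F^+$ are removed, the remaining local degrees sum to more than
$d/2$. Choose the Taylor--Wiles sets $Q_N$ by
\cite[Proposition~6.2.32]{ACC}. They have a common size $k$, and their residue
characteristics split in an imaginary quadratic subfield of $F$. Put $g=2k-4d$
and $h=2k+4|S|-1$.

Part (A) is \cite[Lemma~6.2.25]{ACC}, which rests on
\cite[Proposition~3.1]{Tay} and \cite[\S2.4.1]{CHT}. The dimension it gives is
$1+4|S|+2d+g=n$. Part (B) is \cite[Theorem~2.4.10]{ACC} together with Franke's
decomposition of cohomology, from which that theorem is proved.

For (C), let $\Delta_N$ be the maximal $l$-power quotient of
$\prod_{w\in Q_N}((\cO_F/w)^\times)^2$. Let $\cT$ be the power series ring over
$\cO$ in the $4|S|-1$ framing variables. Then $\Lambda_N=\cT[\Delta_N]$ is a
quotient of $\Lambda=\cT[[\Z_l^{2k}]]$ of the required kind. The complex
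$C_N^\bullet$ is the extension of scalars to $\Lambda_N$ of the localized
$\Delta_N$-equivariant cohomology complex at level $K_1(Q_N)$ in
\cite[\S6.5.1]{ACC}, and $\bT_N$ is the corresponding abstract Hecke algebra.
The coefficients are $\cV$ or its twist by $\chi^{-1}$, and these coincide
modulo $\varpi$. The second isomorphism is \cite[Lemma~6.5.9]{ACC}, since the
norm identifies $\Delta_N$-coinvariants with $\Delta_N$-invariants on free
modules. It is built from level-changing maps and Hecke operators away from
$v$, so it commutes with $\cH$.

For (D), \cite[Proposition~6.5.11]{ACC} gives the Galois representation, and a
surjection from the global deformation ring to the Hecke algebra modulo an
ideal of bounded nilpotence degree. Adjoin the framing variables, and compose
with the surjection from $R^\bullet$ given by \cite[Proposition~6.2.32]{ACC}.

For (E), we may work before extending scalars to $\cT$, because $D$ is
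invariant under conjugation and two choices of $z$ differ by an element of
$J_N^1$. Let $A$ be the commutative algebra of endomorphisms of $H^*(C_N^1)$
generated by $T_N^1$ and the centres of the Iwahori--Hecke algebras at
$\Sigma$. Apply \cite[Theorem~3.1.1]{ACC} at level $K_1(Q_N)$, with $R=\Sigma$
and with $S\cup Q_N$ enlarged by its complex conjugate. Modulo an ideal of $A$
of bounded nilpotence degree, it gives a representation of $G_F$ in which
$\Frob_w$ has characteristic polynomial $P_w(X)$ for almost all $w$, and
$\Frob_v$ has characteristic polynomial $X^2-tX+s$. After adding $J_N^1A$ to
the ideal, Chebotarev's theorem shows that this representation has the same
characteristic polynomials as $\rho_N$. So a power of $\delta-z$, with exponent
independent of $N$, kills $H^*(C_N^1)$. This cohomology lies in degrees
$[0,4d-1]$, so an endomorphism of $C_N^1$ that kills it has $4d$-th power zero
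\cite[Lemma~2.5]{KT}. Now enlarge $\nu$.
\end{proof}

Let $H_\pi\subset H$ be the subspace on which the $T_{w,i}$, for $w\notin S$,
act as they do on $\pi$. By (B) and strong multiplicity one,
$H_\pi\otimes_{E,\iota}\C$ is a nonzero sum of copies of $(\pi^\infty)^K$, and
$H_\pi$ does not change if finitely many $w$ are omitted from its definition.

\subsection*{The patched complexes}
We now let $N$ tend to infinity.

\begin{prop}\label{prop:patch}
There are perfect complexes $C^1,C^\chi$ over $\Lambda$, and a finite
commutative $\Lambda$-algebra $T$ acting on both, with the following
properties. Write $T^\bullet$ for the image of $T$ in $\End(C^\bullet)$.
\begin{enumerate}
\item There is a $T$-equivariant isomorphism $C^1/\varpi\cong C^\chi/\varpi$.
\item There are nilpotent ideals $J^\bullet\subset T^\bullet$ and surjections
of $\cO$-algebras $f^\bullet:R^\bullet\to T^\bullet/J^\bullet$.
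\item $\cH$ acts on $C^1$, commuting with $T$, and $(\delta-z)^\nu=0$ for some
lift $z\in T^1$ of $f^1(D)$.
\item $H^*(C^1/\ga)[1/l]=H$ as $\cH$-modules, and each $T_{w,i}$ with
$w\notin S$ acts on $H$ as an element of $T$.
\item If $\rho$ is unramified at $v$, then any lift to $T^1$ of an element of
$f^1(\gi)$ acts nilpotently on $H_\pi$.
\end{enumerate}
\end{prop}

\begin{proof}
Represent $R\Gamma(X_K,\cV)_\gm$ and the $C_N^\bullet$ by minimal complexes,
that is, with differentials vanishing modulo the maximal ideal. A
quasi-isomorphism of minimal complexes is an isomorphism. We may therefore fix
a basis of $R\Gamma(X_K,\cV)_\gm$, lift it to $C_N^1$, and lift the resulting
basis of $C_N^1/\varpi$ to $C_N^\chi$. The isomorphisms in (C) are then
identity matrices, and the ranks do not depend on $N$.

Fix a nonprincipal ultrafilter on the positive integers. Given an element of
$\prod_N\Lambda_N$, lift its entries to the compact ring $\Lambda$ and take
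their limit along the ultrafilter. The limit is independent of the lifts, since
$\ker(\Lambda\to\Lambda_N)\subset\gm_\Lambda^N$. This defines a
$\Lambda$-algebra homomorphism $\prod_N\Lambda_N\to\Lambda$, compatible with
reduction modulo $\varpi$ and modulo $\ga$. Applying it to the matrices of the
differentials defines $C^\bullet$. Applying it to chain maps and homotopies
defines a ring homomorphism
\[
\prod_N\End(C_N^\bullet)\longrightarrow\End(C^\bullet).
\]
Let $T$ be the image of $\prod_N\bT_N$ in the finite $\Lambda$-module
$\End(C^1)\times\End(C^\chi)$. Let $J^\bullet$ be the image of
$\prod_NJ_N^\bullet$, so that $(J^\bullet)^\nu=0$. Let $f^\bullet$ be induced
by $(f_N^\bullet)_N$, and let $\cH$ act diagonally.

Now (1) and (3) follow from (C) and (E). Also $C^1/\ga$ is the fixed complex
$R\Gamma(X_K,\cV)_\gm$, and a sequence $(z_N)$ acts on $H$ as the limit of the
endomorphisms $z_N$. This gives (4), because a given $w$ lies in only finitely
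many $Q_N$.

For (2), we drop the superscripts and prove that $f$ is surjective. Any
$z\in T/J$ is the image of a sequence $(f_N(r_N))_N$ with $r_N\in R$. Let $r$
be the limit of the $r_N$ in the compact ring $R$, and fix $j\ge1$. Then
$r_N-r\in\gm_R^j$ for all $N$ in some member of the ultrafilter, and the other
indices do not affect limits. Expressing these differences in a fixed finite
set of generators of $\gm_R^j$ gives $z-f(r)\in f(\gm_R)^j(T/J)$. The image of
$\gm_R$ lies in the Jacobson radical of $\prod_NT_N/J_N$, hence in that of its
Noetherian quotient $T/J$. Krull's intersection theorem gives $z=f(r)$.

For (5), let $r\in\gi$ and let $z_N\in T_N^1$ lift $f_N^1(r)$. The algebra
$T_N^1$ preserves $H_\pi$. Any character $\theta:T_N^1\to\Qlbar$ occurring in
$H_\pi$ kills $J_N^1$, and $\theta\circ\rho_N$ has the same Frobenius
polynomials as the irreducible representation $\rho$. Hence
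$\theta\circ\rho_N\cong\rho$ is unramified at $v$, and $\theta(z_N)=0$. Thus
$z_N^{\dim H}$ kills $H_\pi$ for every $N$, and the same holds in the limit.
Any other lift of $f^1(r)$ differs from this limit by an element of $J^1$.
\end{proof}

We use $f^\bullet$ to regard the closed subset
$\Spec T^\bullet\subset\Spec T$ as a closed subset of $\Spec R^\bullet$. It
contains the support of the $T$-module $H^*(C^\bullet)$.

\begin{prop}\label{prop:support}
The support of $H^*(C^1)$ is all of $\Spec R^1$.
\end{prop}

\begin{proof}
For a finite $T$-module $M$ of dimension at most $m$, let $[M]_m$ be the formal
sum $\sum\length(M_\gp)\,\gp$ over the primes with $\dim T/\gp=m$. For a
complex, take the alternating sum over its cohomology. Put
$Z^\bullet=[C^\bullet]_n$. By (A), this is a combination of generic points of
$\Spec R^\bullet$. We will show that every generic point of $\Spec R^1$ occurs
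in $Z^1$.

\emph{Step 1: $Z^1\ne0$.} We use \cite[Lemma~6.2]{CG}: if a complex of finite
free modules over a regular local ring lies in $m+1$ consecutive degrees and is
not acyclic, then its cohomology has support of codimension at most $m$, and in
case of equality the cohomology lies in a single degree. The regular local ring
$\Lambda_\ga$ has residue field $E$, and $H^*(C^1\otimes_\Lambda E)=H$. By (B),
the minimal model of $C^1_\ga$ satisfies these hypotheses with $m=2d-1$. On the
other hand, $T$ is finite over $\Lambda$, so $H^*(C^1)$ has dimension at most
$n=\dim\Lambda-(2d-1)$ over $\Lambda$. We are therefore in the case of
equality. Choose a prime $\gq\subset\ga$ of height $2d-1$ in the
$\Lambda$-support, and a prime $\gp$ above $\gq$ in the $T$-support. Then
$\dim T/\gp=n$, and $H^i(C^1)_\gp\ne0$ for exactly one $i$. So $\gp$ occurs in
$Z^1$.

\emph{Step 2: reduction modulo $\varpi$.} For $\gp\in\Spec T^\bullet$ with
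$\dim T/\gp=n$, put $\red\gp=[T/(\gp,\varpi)]_{n-1}$, and extend linearly. For
a finite $T^\bullet$-module $M$,
\[
\red[M]_n=[M/\varpi M]_{n-1}-[M[\varpi]]_{n-1}.
\]
The right side is defined because $\dim R^\bullet/\varpi=n-1$. Both sides are
additive in $M$, by the snake lemma, so it suffices to check $M=T/\gp$. If
$\dim M=n$, the formula is the definition. If $\varpi\in\gp$, the left side is
zero and the terms on the right cancel. In the remaining case all three terms
vanish. The exact sequences
\[
0\to H^i(C^\bullet)/\varpi\to H^i(C^\bullet/\varpi)\to
H^{i+1}(C^\bullet)[\varpi]\to0
\]
now give $\red Z^\bullet=[C^\bullet/\varpi]_{n-1}$. Hence
$\red Z^1=\red Z^\chi$, by Proposition~\ref{prop:patch}(1).

\emph{Step 3: counting components.} Let $b$ be the number of irreducible
components of $\Spec R^1/\varpi\cong\Spec R^\chi/\varpi$. All of them have
dimension $n-1$. For a minimal prime $\gp$ of $R^1$, let $b_\gp\ge1$ be the
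number that lie on $\Spec R^1/\gp$. By (A), these sets of components form a
partition, so $\sum_\gp b_\gp=b$. For the same reason there is no cancellation
in $\red Z^1$: the number of primes occurring in it is the sum of the $b_\gp$
over the $\gp$ occurring in $Z^1$. This is positive by Step~1. Since
$\Spec R^\chi$ is irreducible, the number of primes occurring in $\red Z^\chi$
is $0$ or $b$. The two numbers agree by Step~2, so every $\gp$ occurs in $Z^1$.
\end{proof}

\section{Local--global compatibility}

\begin{prop}\label{prop:lowering}
In the situation of Section~\ref{sec:patching}, if $\rho$ is unramified at $v$,
then so is $\pi$.
\end{prop}

\begin{proof}
Suppose that $\pi_v$ has no nonzero spherical vector, so that $uH_\pi=0$. By
Proposition~\ref{prop:support} we may identify $\Spec T^1$ with $\Spec R^1$.
Let $x$ be the kernel of a character $T^1\to\Qlbar$ occurring in $H_\pi$. It
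contains $y_1,\dots,y_h$ but not $\varpi$. By parts (4) and (5) of
Proposition~\ref{prop:patch}, we have $H_x=(H_\pi)_x$ and $\gi\subset x$.

We first show that $\delta$ kills $H^*(C^1)_x$. Let $e$ be the idempotent
$u/(q+1)$, and consider the finite $T^1_x$-modules
\[
M_j=e\,H^*\bigl(C^1/(y_1,\dots,y_j)\bigr)_x,\qquad 0\le j\le h.
\]
The long exact sequence for multiplication by $y_{j+1}$ gives an injection
$M_j/y_{j+1}M_j\hookrightarrow M_{j+1}$. Since $M_h=eH_x=0$, Nakayama's lemma
and descending induction give $M_0=0$. So $u$ kills $H^*(C^1)_x$, and by
Lemma~\ref{lem:hecke} so does $\delta$.

Next we find a prime $\gp\subset x$ with $D\notin\gp$. The ring $R_v^1/\gi$
classifies the unramified lifts of the trivial representation. Hence
\[
R^1/\gi R^1=B[[Y_{11},Y_{12},Y_{21},Y_{22}]],\qquad
\rho_v^\square(\Frob_v)=1+(Y_{ij}),
\]
where $B$ is the completed tensor product of the remaining factors of $R^1$.
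Let $\gq$ be the contraction of $x$ to $B$, and let $\gp$ be the kernel of
$R^1\to(B/\gq)[[Y_{ij}]]$. This is a prime contained in $x$. In the image of
$D$, the monomial $Y_{12}Y_{21}$ has coefficient $(q+1)^2\ne0$. So
$D\notin\gp$.

Let $z$ be as in Proposition~\ref{prop:patch}(3). On the localization
$H^*(C^1)_\gp$ of $H^*(C^1)_x$, the operator $\delta$ is zero, $z$ is
invertible, and $(\delta-z)^\nu=0$. Thus $H^*(C^1)_\gp=0$, contrary to
Proposition~\ref{prop:support}.
\end{proof}

\begin{theorem}\label{thm:one-prime}
Let $\iota:\Qlbar\iso\C$ be good for $\pi$. Then \eqref{eq:lgc} holds at every
finite place $v\nmid l$.
\end{theorem}

\begin{proof}
By Varma's theorem, the two sides have the same underlying Weil group
representation. If the generic representation $\pi_v$ is not special, this Weil
group representation is not of the form $\mu\oplus\mu\lvert\cdot\rvert$. Both
monodromy operators then vanish, and \eqref{eq:lgc} holds whether or not
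$\iota$ is good.

If $\pi_v$ is special, then up to isomorphism exactly two Weil--Deligne
representations have the given Weil group representation, one with zero
monodromy and one with nonzero monodromy. Suppose that the monodromy operator
of $\rho|_{G_{F_v}}$ is zero. Make the base change of Lemma~\ref{lem:bc}, and
replace $v$ by a place above it. Then $\pi_v$ is still special and the
monodromy operator is still zero. By (P1), $v$ lies in $\Sigma$ and $\pi_v$ is
an unramified twist of the Steinberg representation. By Varma's theorem,
inertia acts trivially in $\WD(\rho|_{G_{F_v}})$. So $\rho$ is unramified at
$v$ while $\pi$ is not, contradicting Proposition~\ref{prop:lowering}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\pi$ has no special component, the first paragraph of the preceding proof
gives \eqref{eq:lgc} for all $l$ and $\iota$. Otherwise combine
Lemma~\ref{lem:good} with Theorem~\ref{thm:one-prime}.
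\end{proof}

\end{document}
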